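# Exact minimum balancing in $nm^{10/11+o(1)}$ time, and minimum mean cycles in almost-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Young, Tarjan and Orlin solved the minimum-balance and parametric shortest path problems in $O(nm+n^2\log n)$ time. We give a randomized algorithm for exact minimum balancing with real costs that runs in $nm^{10/11+o(1)}$ time, a polynomial improvement at every density. We also find the critical parameter of the parametric problem, and hence a minimum mean cycle, in $m^{1+o(1)}$ time. Neither bound depends on the costs. Finally, we show that computing all parametric shortest path trees is equivalent to min-plus matrix multiplication.

## 1. Introduction

Let $G=(V,E)$ be a digraph with $n$ vertices, $m$ edges and real costs $c$, where $n\le m\le n^2$. For an edge function $g$ and a potential $\pi:V\to\mathbb R$, write $g^\pi(uv)=g(uv)+\pi(u)-\pi(v)$.

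- **Minimum balance.** Given a strongly connected $G$, find $\pi$ such that, under $c^\pi$, the cheapest edges entering and leaving each nonempty proper vertex set have equal cost.
- **Parametric shortest paths** [5]. Given $b:E\to\{0,1\}$, put $c_\lambda=c-\lambda b$. Edges with $b=1$ are *parameterized*. Call $\lambda$ *feasible* if $c_\lambda$ has no negative cycle. Find the largest feasible value $\lambda^*$, and a shortest path tree from a given source for every feasible $\lambda$. When $b\equiv1$, $\lambda^*$ is the minimum cycle mean.

### Previous results

Young, Tarjan and Orlin [1] solve both problems in $O(nm+n^2\log n)$ time. Orlin and Végh [3] record this as the best bound for exact balancing, and I know of no later improvement. They obtain constant-factor approximate balancing in $O(m\sqrt n\log n)$ time.

For the minimum mean cycle with real costs, the standard bound is Karp's $O(nm)$ [4]. Min-plus multiplication recently became truly subcubic [9], with a bound of $O(n^{2.99298})$ for real entries [10]. This helps only on very dense graphs. Near-linear algorithms exist for integer costs, but their time depends on the bit length of the costs [6, 7].

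Hair, Li, Li and Zhang [8] compute shortest paths with real, possibly negative, costs in $m^{1+o(1)}$ time. This tests one value of $\lambda$. Bisection with that test does not find $\lambda^*$ in a number of steps independent of the costs.

### New results

As in [1], arithmetic and comparisons on reals take unit time. The randomized algorithms succeed with high probability.

**Theorem 1.** An exact minimum-balancing potential can be found by a randomized algorithm in $nm^{10/11+o(1)}$ time.

This is $O(n^{1.91})$ for $m=O(n)$ and $O(n^{2.82})$ for dense graphs.

**Theorem 2.** The value $\lambda^*$ and, if it is finite, a cycle attaining it can be found with an expected $\log^{O(1)}m$ shortest path computations and $\tilde O(m)$ further work. In particular, a minimum mean cycle can be found by a randomized algorithm in $m^{1+o(1)}$ time.

Theorem 2 alone does not improve balancing, which may need $n-1$ successive minimum mean cycles.

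**Theorem 3.** The full parametric shortest path problem on $n$ vertices reduces to $O(\log n)$ min-plus products of order $n$, so it can be solved deterministically in $O(n^{2.993})$ time. Conversely, a min-plus product reduces to one instance on $O(n)$ vertices.

Theorem 3 is a short complement that uses standard techniques. It improves [1] only for dense graphs.

### Tools

**(T1)** [8, Theorem 1.1] Single-source shortest paths with real costs can be computed by a Las Vegas algorithm in $m^{1+o(1)}$ time with high probability. Stopping it at its time bound and checking its output gives a *test*, which returns the distances or reports a negative cycle.

**(T2)** [6, low-diameter decomposition] Given nonnegative integer lengths $w$ and a positive integer $D$, one can delete edges in $\tilde O(m)$ time so that any two vertices in the same remaining strong component are at distance at most $D$ in the input graph. Edge $e$ is deleted with probability $O(w(e)\log^2n/D+n^{-10})$.

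**(T3)** (Parametric search [11].) Suppose an algorithm has work $W$ and polylogarithmic parallel depth, and compares only affine functions of a parameter. It can be simulated at an unknown parameter value with $\tilde O(W)$ work and polylogarithmically many comparisons of that value with given numbers.

We make polynomially many subroutine calls, each with polynomially small error probability, so we analyse the algorithms as if no call errs. Restarts turn expected time bounds into high-probability bounds. We assume $m$ exceeds a large constant.

We also borrow the ideas of discarding edges of large slack [15], exponential shifts [12], isolation [13], random priorities for sampling ancestors [14], and roundtrip covers [16].

## 2. The critical parameter: proof of Theorem 2

In this section parallel edges are allowed, and $m$ bounds the numbers of both vertices and edges. We have $\lambda^*=-\infty$ exactly when the unparameterized edges contain a negative cycle. Otherwise, $\lambda^*=+\infty$ exactly when no cycle has a parameterized edge. So assume $\lambda^*$ is finite. Then $|\lambda^*|\le\sum_e|c(e)|$.

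The idea is as follows. An undirected cycle of nearly tight edges with nonzero signed $b$-sum gives an accurate estimate of $\lambda^*$, however many bits that takes. We use sampled cycles of this kind to discard edges. We then apply a potential to $b$ that halves, in expectation, its support on an optimal cycle. That support can never become empty.

### 2.1 Slacks and brackets

For feasible $\lambda$, let $d_\lambda(v)$ be the least $c_\lambda$-cost of a path ending at $v$, possibly empty. Define the slack
$$s_\lambda(uv)=c_\lambda(uv)+d_\lambda(u)-d_\lambda(v)\ge0,$$
and put $\sigma=s_{\lambda^*}$. Since $0\le d_\lambda-d_{\lambda^*}\le(m-1)(\lambda^*-\lambda)$, we have $|s_\lambda(e)-\sigma(e)|\le m(\lambda^*-\lambda)$. Fix a simple cycle $C^*$ with $b(C^*)\ge1$ on which $\sigma=0$.

A *route* is a walk that may traverse edges backwards. Write $g(W)$ for the signed sum of $g$ along a route $W$, and $\|W\|$ for the unsigned sum of $\sigma$. If $W$ is closed, then
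$$|c(W)-\lambda^*b(W)|=|\sigma(W)|\le\|W\|.\tag{1}$$
All our routes have at most $7m$ edges.

We maintain a *bracket* $\lambda\le\lambda^*\le\lambda+\delta$, whose width $\delta>0$ never increases. Whenever the bracket is set, edges with $s_\lambda(e)>2m\delta$ become permanently *dead*. The other edges are *live*. Thus
$$e\text{ live}\Rightarrow\sigma(e)\le3m\delta,\qquad e\text{ dead}\Rightarrow\sigma(e)>\delta.\tag{2}$$
The edges of $C^*$ never die. Tests are always run on the whole graph.

### 2.2 Two tasks and three operations

One algorithm will perform both of the following tasks. The first is a subroutine of the second.

- **Estimate$(x)$**, for infeasible $x$: find $\Delta=x-\lambda^*$ within a factor $m^{O(1)}$. Put $g=c_x$ and $\eta=\Delta/(2m)$. All brackets in this task have $\lambda+\delta=x$.
- **Solve**: find $\lambda^*$. Put $g=b$, $\eta=m^{-3}$ and $\Delta=0$.

In both tasks $\Delta\le\delta$ always holds, and $|g(C^*)|>m\eta$. Call a number $y$ *small* if $|y|\le\eta$, and *large* if $|y|\ge m^3\eta$.

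We need three operations, on lists of length $O(m)$. Each operation is allowed to finish the task instead.

- **Classify** labels every number in a list as small or large. In Solve it is applied only to integers.
- **Shrink** divides $\delta$ by at least $m^5$.
- **Break** receives closed routes $W$ with $|g(W)|>\eta$, specified by the values $b(W)$ and $c(W)$. It makes $\delta\le\|W\|/m^4$ for all of them. By (2), each then contains a dead edge.

**Lemma 4.** Each operation takes $O(\log m)$ tests and $\tilde O(m)$ further work. In Solve, Break also makes at most one call to Estimate.

*Proof.* First consider Estimate. We have $t\ge\Delta$ exactly when $x-t$ is feasible, so a test compares any number with $\Delta$.

To classify, use binary search to compare all the numbers $2m|y|$ and $2|y|/m^2$ with $\Delta$. Each $y$ is then certified small or large, unless $2|y|/m^2<\Delta\le2m|y|$, which finishes the task.

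To shrink, compare $\delta/m^5$ with $\Delta$. Either it is a valid new width, or the task is finished.

To break, first classify the numbers $g(W)$. Unless the task finishes, they are all large. Then $|g(W)|\ge\Delta$, and (1) gives $\|W\|\ge|g(W)|-7m\Delta\ge|g(W)|/2$. Replace $\delta$ by $\min(\delta,\min_W|g(W)|)$ and shrink.

Now consider Solve. Classify is trivial, and Shrink is bisection. For Break, put $x_W=c(W)/b(W)$. By (1), $|x_W-\lambda^*|\le\|W\|$. Binary search finds the largest feasible and the smallest infeasible $x_W$, where they exist. For each of these values $x$, we estimate $|x-\lambda^*|$ within a factor $m^{O(1)}$.

If $x$ is infeasible, call Estimate. If $x$ is feasible, find the least $t$ such that the edges with $s_x\le t$ contain a cycle with a parameterized edge, using binary search and strong components. Then
$$\lambda^*-x=\min_{C:\,b(C)\ge1}\frac{s_x(C)}{b(C)}\in[t/m,\,mt].$$
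If $t=0$, the task is finished.

Given the estimate, $O(\log m)$ bisections produce a bracket of width at most $|x-\lambda^*|/m^4$. Keep the narrowest bracket found so far. ∎

### 2.3 The algorithm

The algorithm keeps a potential $\phi$, initially zero, and runs in *phases*. A phase begins by classifying $g^\phi(e)$ for all live edges. Edges with a small value are *neutral* throughout the phase. A *neutral path* is a directed path, possibly empty, of live neutral edges. Ancestors and descendants refer to neutral paths. Two vertices are *linked* if a live edge or a neutral path joins them, in either direction.

If $P$ is an $s_\lambda$-shortest neutral path and $P'$ is a neutral path with the same ends, then
$$\|P\|\le\|P'\|+2m\Delta.\tag{3}$$
Indeed, in Solve we have $b(P)=b(P')$, so $P$ is also $\sigma$-shortest. In Estimate, the difference $\|P\|-\|P'\|$ equals $g(P)-g(P')+\Delta(b(P)-b(P'))$, which is at most $2m\eta+m\Delta$.

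**Random lengths.** For $0<\gamma<1$, let $J(\gamma)=\lceil\log_{1+\gamma}m^3\rceil$. A *$\gamma$-variable* $Y$ takes the value $j\in\{0,\dots,J(\gamma)\}$ with probability proportional to $(1+\gamma)^j$. Summing a geometric series gives, for every integer $j$,
$$\Pr[Y=j]\le\gamma\Pr[Y<j]+m^{-3}.\tag{4}$$
Put $\beta=1/100$, $D=5J(\beta)$ and $M=J(\beta/D)$. Then $D=O(\log m)$ and $M=O(\log^2m)$.

For an edge set $A$, the digraph $X(A)$ has a root and three nodes $v,v^+,v^-$ for each vertex $v$. Its arcs are:

- A root arc to each $v$, of length $5MY_v$, where $Y_v$ is a $\beta$-variable.
- *Toll arcs* $v\to v^+$ and $v\to v^-$ for each $v$, and $u\to v$ and $v\to u$ for each non-neutral $uv\in A$. Each toll arc $a$ has length $M+Y_a$, where $Y_a$ is a $(\beta/D)$-variable.
- Arcs of length zero: $v^\pm\to v$ for each $v$, and $u^+\to v^+$ and $v^-\to u^-$ for each neutral $uv\in A$.

All the variables are independent. The distance from the root to $v$ is at most $DM$, so a shortest path to $v$ has at most $D$ toll arcs. If $A$ is the live set, linked vertices are within distance $2M$ of each other in both directions.

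**A round** has five steps.

1. Draw fresh lengths on $X(A)$, where $A$ is the live set. Run Dijkstra's algorithm, breaking ties by the total slack $s_\lambda$ of the neutral edges used. The path to $v$ starts with a root arc to a *centre* $z_v$, and projects to a route $Q_v$ from $z_v$ to $v$ with at most $3m$ edges. Call $v$ *pure* if all vertices now linked to it have centre $z_v$. During the round, $v$ is *valid* while it is pure and all edges of $Q_v$ are live.

2. Sort the numbers $g^\phi(Q_v)$ and classify the consecutive gaps. Cutting at the large gaps divides the vertices into *classes*. Let $o(v)$ be the least number in the class of $v$. Then $|o(v)-g^\phi(Q_v)|\le m\eta$.

3. For each live non-neutral edge $e=uv$ with valid ends, form the closed route $W_e=Q_u\,e\,Q_v^{-1}$. Classify the numbers $g(W_e)$, and break the routes whose value is large.

4. Number the classes in binary. For each bit position and each bit value, call the vertices with that value *sources* and the others *sinks*. While some valid sink has a valid source as an ancestor, do the following. Order the valid sources randomly. For each such sink $v$, take its first valid source ancestor $u$ and an $s_\lambda$-shortest neutral path $P$ from $u$ to $v$. Break all the routes $Q_uPQ_v^{-1}$.

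5. If $v$ has both a valid ancestor $u$ and a valid descendant, set $o^*(v)=o(u)$. Otherwise set $o^*(v)=0$. Then shrink.

The routes in Steps 3 and 4 are closed because valid vertices are pure. Those in Step 4 satisfy $|g(W)|\ge m^3\eta-m\eta>\eta$, as Break requires. After Step 4, valid vertices joined by a neutral path lie in the same class. Hence $o^*$ is well defined, and it equals $o$ on valid vertices.

The number of rounds in a phase is drawn uniformly from $\{1,\dots,\lceil DM/\beta^2\rceil\}$. The phase ends by adding the last round's $o^*$ to $\phi$. Phases continue until an operation finishes the task.

### 2.4 Analysis

**Lemma 5.** In expectation, a round takes $O(\log^2m)$ operations and $\tilde O(m)$ further work.

*Proof.* Purity is checked by propagating the least and greatest centre names to neighbours, ancestors and descendants. Each iteration of Step 4 is one Dijkstra computation with lexicographic keys (source rank, slack). Route sums are read from the shortest path trees.

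Consider a valid sink $v$ in one iteration. For each valid source ancestor $u$, put
$$\kappa(u)=\|Q_u\|+\min_P\|P\|+\|Q_v\|,$$
where $P$ ranges over the neutral $u$–$v$ paths at the start of the iteration. Let $\delta$ be the width after Break. By (3), the chosen source $u$ has $\kappa(u)\ge(m^4-2m)\delta$.

If $v$ stays valid and $u'$ stays a valid source ancestor of it, then (2) gives $\kappa(u')\le21m^2\delta<\kappa(u)$. Since $u$ was uniformly random, the number of such source–sink pairs at least halves in expectation. So each of the $O(\log m)$ loops has $O(\log m)$ expected iterations. ∎

**Lemma 6.** For each vertex $v$, the probability that a phase is completed with $v$ invalid at the start of its last Step 5 is at most $1/12$.

*Proof.* **Purity.** Let $S_z$ be the least length of a path to $v$ that starts with the root arc to $z$, and let $t_z=\min_{z'\ne z}S_{z'}$. If a vertex linked to $v$ has centre $z\ne z_v$, then $t_z\le S_z\le t_z+4M$.

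Given all other lengths, at most one value of $Y_z$ satisfies these inequalities, and every smaller value makes $S_z$ the unique minimum. Summing (4) over $z$ shows that $v$ is impure with probability at most $\beta+m^{-2}\le2\beta$.

**Isolation.** Call the lengths *isolating* if all shortest paths to $v$ use the same toll arcs. They then use them in the same order, because tolls are positive.

Given all other lengths, at most one value of $Y_a$ puts a toll arc $a$ on some but not all shortest paths. Every smaller value puts it on all of them. At most $D$ toll arcs lie on all shortest paths. By (4), isolation fails with probability at most $(\beta/D)D+4m^{-2}\le2\beta$.

**Survival.** Let $F(A)\in[0,DM]$ be the expected distance from the root to $v$ in $X(A)$. It cannot decrease when $A$ shrinks.

Condition on the state at the start of a round, with live set $A$. Let $\xi$ be the largest number with $\Pr[\|Q_v\|\ge\xi]\ge4\beta$. Call a completed round *productive* if $\delta<\xi$ at the start of Step 5. If $Q_v$ has a dead edge at that moment, then $\|Q_v\|>\delta$. In that case either the round is productive or $\|Q_v\|>\xi$, and the latter has probability at most $4\beta$.

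We claim that a productive round raises $F$ by at least $2\beta$. Put $\varepsilon=\xi/m^5$. After Shrink we have $\Delta\le\delta<\varepsilon$, so the live set lies in
$$A^\circ=\{e\in A:\sigma(e)\le3m\varepsilon\}.$$
Consider any isolating lengths on $X(A)$ for which $\|Q_v\|\ge\xi$. Such lengths have probability at least $2\beta$. Suppose the distance to $v$ were unchanged in $X(A^\circ)$. Then some path there would use the same toll arcs, in the same order, as the path defining $Q_v$. Each neutral segment of $Q_v$ is $s_\lambda$-shortest, so (3) would give
$$\|Q_v\|\le D(3m^2\varepsilon+2m\varepsilon)<\xi,$$
a contradiction. So the distance, an integer, rises by at least one. Hence $F(A^\circ)\ge F(A)+2\beta$, proving the claim.

There are therefore at most $DM/(2\beta)$ productive rounds. The last round is chosen uniformly and independently, so it is productive with probability at most $\beta$. The total probability is at most $2\beta+4\beta+\beta<1/12$. ∎

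*Proof of Theorem 2.* Let $h$ be the number of non-neutral edges of $C^*$ in a phase, with $h=0$ once the task is finished. Until then $h\ge1$, because $|g^\phi(C^*)|=|g(C^*)|>m\eta$. We count the edges of $C^*$ whose value can be large in the next phase.

Suppose a non-neutral edge $e$ of $C^*$ has valid ends at the start of the last Step 5. Then $W_e$ is still live, so $g(W_e)$ was small. Hence $|g^{\phi+o^*}(e)|\le(2m+1)\eta$, which is not large.

The rest of $C^*$ consists of at most $h$ neutral paths. On each, the vertices with both a valid ancestor and a valid descendant form an interval. The function $o^*$ is constant on this interval and zero outside it. So at most two edges of the path change value, and none does if both ends of the path are valid.

By Lemma 6, the next value of $h$ has expectation at most $h\cdot\frac2{12}+2h\cdot\frac2{12}=h/2$. The expected number of phases is therefore $O(\log m)$.

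Lemmas 4 and 5 now give the claimed cost, first for Estimate and then for Solve. Given $\lambda^*$, one test computes $\sigma$, and the strong components of the edges with $\sigma=0$ yield the cycle. ∎

## 3. Minimum balancing: proof of Theorem 1

### 3.1 Levels and contractions

A minimum-balancing potential $\pi^*$ exists [1, 2]. Call $c^*(e)=c^{\pi^*}(e)$ the *level* of $e$. Levels are used only in the analysis.

Every edge $e=uv$ lies on a cycle whose levels are at most $c^*(e)$. Otherwise, the set reachable from $v$ by such edges would be unbalanced.

To *contract* a simple cycle, apply a potential that gives all its edges equal cost, identify its vertices, and delete loops. Parallel edges are kept. A contraction is *correct* if the cycle has minimum mean.

After any sequence of correct contractions, the costs of the current graph $H$ differ from the levels by a potential on $H$. To see this, assume it holds for $H$. By the cycle property above, the minimum cycle mean $\ell(H)$ is the least level in $H$, and every edge of a minimum mean cycle has that level. Equalizing the cycle therefore makes the difference potential constant on it, which preserves the invariant.

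When one vertex remains, the accumulated potential is $\pi^*$ up to a constant. This is the method of Schneider and Schneider [2]. We speed it up by guessing many contractions at once.

A *proposal* is a list of cycles, each simple in the graph obtained by contracting its predecessors. To *advance* by a proposal, contract its longest correct prefix. Then contract one more minimum mean cycle, unless only one vertex remains.

**Lemma 7.** Advancing takes $m^{1+o(1)}$ time.

*Proof.* Let the proposed cycles have means $\ell_1,\ell_2,\dots$, and let $H_j$ be the graph after $j$ contractions. The first $j$ contractions are correct if and only if

- $\ell_1\le\dots\le\ell_j\le\ell(H_j)$, where $\ell=\infty$ for a single vertex; and
- every loop deleted in a step $i\le j$ has cost at least $\ell_i$.

Necessity follows from the invariant. For sufficiency, take a potential on $H_j$ that makes all costs at least $\ell_j$. Pulled back to $H_{i-1}$, it makes all costs at least $\ell_i$.

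All the loop conditions can be checked in $\tilde O(m)$ time by always merging smaller vertex sets into larger ones. Binary search on $j$, using Theorem 2, finds the longest correct prefix. ∎

### 3.2 A stage and its first proposal

Put $k=\lceil m^{1/11}\rceil$ and $K=k^2$. The algorithm runs in *stages* of three steps until one vertex remains. We show that each stage takes $m^{1+o(1)}$ time, and that the expected number of stages is $\tilde O(n/k)$.

**Step 1.** Compute $\lambda=\ell(H)$ and apply a potential that makes $w=c-\lambda\ge0$. Contract the strong components of the edges with $w=0$. This is a sequence of correct contractions, after which all levels in $H$ exceed $\lambda$.

Let $r(e)>0$ be the least $w$-length of a cycle through $e$ in the resulting graph. By §3.1,
$$c^*(e)-\lambda\le r(e)\le n\,(c^*(e)-\lambda).\tag{5}$$

**Lemma 8.** There is an $\alpha=O(\log^2m)$ such that, for any $R>0$, we can compute in $\tilde O(m)$ time a set $A(R)$ that with high probability satisfies
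$$\{e:r(e)\le R\}\subseteq A(R)\subseteq\{e:r(e)\le\alpha R\}.$$

*Proof.* Discard the edges with $w>R$. Give the others length $\lceil mw/R\rceil$, computed by binary search, and pad the graph to $m$ vertices. Apply (T2) with $D$ a large constant times $m\log^2m$.

A cycle of $w$-length at most $R$ has rounded length at most $2m$, so it survives with probability at least $1/2$. An edge inside a surviving strong component has $r(e)\le R+DR/m$. Take the union of these edges over $O(\log m)$ trials. ∎

**Step 2.** If $H$ has at most $m/k$ edges, let $A=E(H)$, and omit Step 3.

Otherwise, consider the *candidates* $2^iw(f)$, where $w(f)>0$ and $|i|\le\lceil\log_2 2m\rceil$. The set $A(\cdot)$ is empty at the least candidate and contains every edge at the greatest. Binary search finds consecutive candidates $R<R'$ with
$$|A(R)|\le m/k<|A(R')|.$$
Set $A=A(R)$ and $B=A(m^2R)$.

In either case, propose $k$ successive minimum mean cycles of the subgraph $A$, stopping early if it becomes acyclic. Then advance. By Theorem 2 and Lemma 7, this takes $k(m/k)^{1+o(1)}+m^{1+o(1)}$ time.

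**Step 3.** Build the second proposal from $B$ as in §3.3, and advance.

Call a stage *short* if it is not the last and Steps 2 and 3 together reduce the number of vertices by less than $k$. At most $n/k+1$ stages are not short. In a short stage $R$ is defined, since for $A=E(H)$ the whole first proposal is correct.

Sort the $m$ levels of $G$. The values at positions divisible by $\lfloor m/k\rfloor$ are *landmarks*, and there are at most $2k$ of them. Write $\lambda'$ for the value of $\lambda$ in the next stage.

**Lemma 9.** In a short stage, $(\lambda,\lambda+2\alpha R]$ contains a landmark, and $\lambda'-\lambda>R/k$.

*Proof.* Let $e\in A(R')$. We have $w(f)\le r(e)\le nw(f)$ for some edge $f$, so some candidate lies in $[r(e)/(2\alpha),\,r(e)/\alpha)$. This candidate is less than $R'$, hence at most $R$. Thus $r(e)\le2\alpha R$. By (5), more than $m/k$ levels lie in $(\lambda,\lambda+2\alpha R]$, so one of them is a landmark.

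Fewer than $k$ cycles of the first proposal were accepted. So the extra cycle contracted in Step 2 has an edge $e\notin A$, since otherwise one more proposed cycle would have been correct.

The vertex created by this contraction consists of at most $k$ vertices of the graph after Step 1. They are strongly connected by the edges of the contracted cycles, which include $e$ and have levels at most $\lambda'$. Hence $R<r(e)\le k(\lambda'-\lambda)$. ∎

Let $\mu$ be the least landmark above $\lambda$. Put $\tau=\mu-\lambda$, $\tau'=\mu-\lambda'$ and $L=2\alpha k$. At most $2k$ short stages have $\lambda'\ge\mu$. Call the other short stages *slow*.

In a slow stage, Lemma 9 gives $\tau/(2\alpha)\le R<k\tau$ and
$$0<\tau'\le(1-1/L)\tau.\tag{6}$$
From now on, $H$ is the graph after Step 2, and $B$ is restricted to its edges. Write $E_{\le t}$ for the edges of $G$ with level at most $t$. By (5) and Lemma 8, a slow stage satisfies
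$$E(H)\cap E_{\le\lambda+2\tau}\ \subseteq\ B\ \subseteq\ E_{\le\lambda+m^3\tau}.\tag{7}$$

### 3.3 The second proposal

By (6), a long run of slow stages converges geometrically to $\mu$. We will see that, in most of these stages, all but a few edges of a random spanning forest of $B$ have level very close to $\mu$. The forest then predicts the balancing potential, apart from one unknown number and a few jumps. The following procedure optimizes over that number and locates the jumps that matter.

Order $B$ randomly, and let $T$ be the resulting minimum spanning forest of $(V(H),B)$, ignoring directions. Root each tree. For real $x$, let $p_x$ be the potential that vanishes at the roots and gives every edge of $T$ cost $x$. It is affine in $x$.

List the vertices in preorder, one tree after another. Halve this list recursively, and call the resulting intervals *cells*. A cell is *big* if it has at least two vertices. Each vertex lies in at most $\lceil\log_2n\rceil$ big cells.

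We maintain a partition of $V(H)$ into cells, initially a single cell. We also maintain a proposal, initially empty, which involves only vertices in singleton cells. Let $\rho$ be the potential accumulated by its contractions.

The *model graph* has two kinds of nodes. The first kind are the current big cells. The second kind, called *exact nodes*, are the current singleton cells, merged as the proposal prescribes. Put $q_x(v)=p_x(v)$ for $v$ in a big cell, and $q_x(v)=\rho(v)$ otherwise. Each $e\in B$ that is not inside an exact node gives an arc of cost $c^{q_x}(e)$. Loops at big cells are kept.

Let $f(x)$ be the least mean cost of a closed walk with between $1$ and $k$ arcs in the model. This function is concave and piecewise affine. An *iteration* does the following.

1. Find the maximum $f^*$ of $f$ on $I=[\lambda,\lambda+2\alpha R]$. Find walks $W_1,W_2$ that attain $f$ just to the left and just to the right of a maximizer. At an endpoint of $I$, use the inward side for both. Then, at every $x\in I$, one of the two walks has mean at most $f^*$.
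2. If one of the walks visits only exact nodes, its mean is the constant $f^*$. Extract from it a simple cycle of mean at most $f^*$, and append that cycle to the proposal.
3. Otherwise, halve every big cell visited by either walk.

Stop when the proposal has $k$ cycles, when the model has no closed walk with at most $k$ arcs, or after $k+13K\lceil\log_2n\rceil$ iterations.

**Lemma 10.** The second proposal can be built in $\tilde O(m+k^{11})=\tilde O(m)$ time.

*Proof.* There are $\tilde O(k^2)$ iterations, and each adds at most $2k$ cells. So the partition always has at most $N=\tilde O(k^3)$ cells. It suffices to implement an iteration in $\tilde O(N^3)$ time.

For each ordered pair of cells joined by an edge, precompute the lower envelope of the lines $x\mapsto c^{p_x}(e)$. Also sort all the breakpoints. Each edge belongs to $O(\log^2n)$ pairs, so this takes $\tilde O(m)$ time. For a pair of current cells, replacing $p_x$ by $q_x$ adds the same affine function to all their lines. Thus the matrix of cheapest model arcs at any $x$ is available in $\tilde O(N^2)$ time.

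Given $x$ and $y$, subtract $y$ from all arc costs. Then $O(\log k)$ naive min-plus products find a negative closed walk with at most $k$ arcs, if one exists. This decides whether $f(x)<y$, with $\tilde O(N^3)$ work and polylogarithmic depth.

Apply (T3) in $y$, using a sorting network on the critical values of each parallel step. This computes $f(x)$ and a walk attaining it, again with $\tilde O(N^3)$ work and polylogarithmic depth. The coefficients of $y$ are integers, so this computation compares only linear combinations of arc costs. Running it symbolically just left and right of $x$ gives the one-sided slopes of $f$, and so locates $x$ relative to a maximizer.

Binary search over the stored breakpoints now confines a maximizer to an interval on which every envelope is affine. A second application of (T3), in $x$, finds it. ∎

For a slow stage, put $\nu=\tau'/m^3$. Call $e\in T$ an *outlier* if $|c^*(e)-\mu|>\nu$. *Mark* the first and last vertex, in preorder, of the subtree below each outlier. Also mark both ends of every edge of $H$ with level below $\mu-\nu$.

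**Lemma 11.** A slow stage has more than $12K$ marked vertices.

*Proof.* Choose $\pi$ such that $c^\pi=c^*$ on $B$ and $\pi=0$ at the roots. This is possible because no edge of $B$ joins two different trees.

Across a tree edge $e$, the function $p_\mu-\pi$ changes by $\pm(\mu-c^*(e))$. All vertices of an unmarked cell have the same outliers on their root paths. So $p_\mu-\pi$ varies by at most $2n\nu$ on such a cell.

Consider an iteration at whose start the proposal is correct. Let $\ell$ be the minimum cycle mean of the graph obtained by performing the proposal. The stage is short, so Step 3 goes on to contract a minimum mean cycle $C$ of this graph, with $|C|\le k$ and $\ell\le\lambda'$.

By (7), $C\subseteq B$. Its image in the model is a closed walk of mean $\ell$ for every $x$, because the potentials telescope. Hence the model has a short closed walk, and $f^*\le\ell$. In particular, any cycle appended in this iteration has minimum mean.

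By induction, the whole proposal is correct, so it has fewer than $k$ cycles. The procedure therefore uses all its iterations, and at least $13K\lceil\log_2n\rceil$ of them halve cells.

Consider one of these. Since $\mu\in I$, one of its walks $W$ has mean at most $\ell$ at $x=\mu$. This walk visits a big cell. Suppose that all the big cells it visits are unmarked.

Every arc of $W$ has level at least $\ell$. An arc incident to an unmarked cell has level at least $\mu-\nu\ge\ell+\tau'-\nu$. Moreover, $q_\mu-\pi$ is constant on each exact node, because the proposal is correct. So the cost of $W$ at $\mu$ is at least
$$|W|\ell+\tau'-\nu-2kn\nu>|W|\ell,$$
a contradiction.

Thus each of these iterations halves a big cell that contains a mark. Each mark lies in at most $\lceil\log_2n\rceil$ big cells, so there are at least $13K$ marks. ∎

### 3.4 Counting the slow stages

Let $\operatorname{rk}$ and $\operatorname{rk}_H$ denote the rank (spanning forest size) of an edge set in $G$ and in $H$. Deleted edges count as loops of $H$. Since $H$ arises by identifying vertices, submodularity gives
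$$\operatorname{rk}_H(X)-\operatorname{rk}_H(Y)\le\operatorname{rk}(X)-\operatorname{rk}(Y)\qquad\text{for }Y\subseteq X.\tag{8}$$

Let $X(p)$ contain each edge of $X$ independently with probability $p$. Define a measure $\omega$ on the real line by
$$\omega\big((-\infty,t]\big)=\operatorname{rk}(E_{\le t})+\int_0^1\mathbb E\big[\operatorname{rk}(E_{\le t}(p))\big]\,\frac{dp}p.$$
It depends only on the input. The expectation is at most $\min(n,pm)$, so $\omega(\mathbb R)=O(n\log m)$.

**Lemma 12.** Suppose (7) holds, and put $t^+=\lambda+m^3\tau$. For $t\le\lambda+2\tau$, the expected number of edges of $T$ with level above $t$ is at most $\omega((t,t^+])$.

*Proof.* Generate the random order by independent uniform priorities in $[0,1]$. An edge belongs to $T$ exactly when the edges of lower priority do not connect its ends. Hence
$$\Pr[e\in T]=\int_0^1\Pr\big[e\in B(p)\text{ and }e\text{ is a bridge of }B(p)\big]\,\frac{dp}p.$$
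Deleting a bridge lowers the rank by one. By (7), the number of bridges of $B(p)$ with level above $t$ is therefore at most
$$\operatorname{rk}_H(E_{\le t^+}(p))-\operatorname{rk}_H(E_{\le t}(p)).$$
Apply (8), take expectations and integrate. ∎

In a stage where $\mu$ exists and (7) holds, let $t_0$ be the least $t\ge\mu$ with $\omega((t,t^+])\le K$. This number is determined before $T$ is drawn. Call the stage *unlucky* if $t_0\le\lambda+2\tau$ and more than $4K$ edges of $T$ have level above $t_0$. All other stages are *lucky*. By Lemma 12 and Markov's inequality, each stage is unlucky with probability at most $1/4$, given the past.

The *annulus* of a slow stage is
$$\mathcal A=\{y:\ \tau'/m^3<|y-\mu|\le m^3\tau\}.$$

**Lemma 13.** A lucky slow stage has $\omega(\mathcal A)>K$.

*Proof.* Suppose $\omega(\mathcal A)\le K$. Then $t_0\le\mu+\nu\le\lambda+2\tau$. So at most $4K$ outliers have level above $\mu+\nu$.

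All edges of $E_{\le\lambda}$ are loops of $H$. By (8), the edges of $H$ with level below $\mu-\nu$ have rank at most $\omega((\lambda,\mu-\nu))\le K$. They therefore include at most $K$ outliers and touch at most $2K$ vertices.

There are thus at most $2(4K+K)+2K=12K$ marks, contradicting Lemma 11. ∎

It remains to bound how much the annuli overlap. Fix a landmark $\mu$ and a number $d>0$. Consider the slow stages with this landmark that satisfy
$$\tau'/m^6<d\le m^6\tau.\tag{9}$$
All of them have $\tau\ge d/m^6$, and all but the first have $\tau<m^6d$. By (6), there are $O(L\log m)$ such stages.

Call a slow stage *exceptional* if (9) holds for $d=|\mu-\tilde\mu|$, where $\tilde\mu$ is some other landmark. There are $O(k^2L\log m)$ exceptional stages.

**Lemma 14.** Each real number lies in the annuli of $O(L\log m)$ non-exceptional slow stages.

*Proof.* For stages with the same landmark, this follows from the count for (9). It suffices to show that non-exceptional stages $i,j$ with landmarks $\mu_i<\mu_j$ have disjoint annuli.

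Put $d=\mu_j-\mu_i$. Stage $j$ has $\lambda\ge\mu_i$, so $\tau_j\le d$. Since it is not exceptional, $d>m^6\tau_j$. Every point of its annulus is therefore at distance between $d/2$ and $2d$ from $\mu_i$.

Since stage $i$ is not exceptional, either $d\le\tau_i'/m^6$ or $d>m^6\tau_i$. In both cases these points lie outside its annulus. ∎

*Proof of Theorem 1.* By Lemmas 13 and 14, the number of lucky, non-exceptional slow stages is at most
$$O(L\log m)\,\omega(\mathbb R)/K=\tilde O(n/k).$$
The other lucky stages are not short, short but not slow, or exceptional. So there are $\tilde O(n/k+k^3)$ lucky stages in all. This is $\tilde O(n/k)$, because $k^4=O(m^{4/11})=O(n)$.

Each stage is lucky with conditional probability at least $3/4$. The expected total number of stages is therefore $\tilde O(n/k)$.

Only correct contractions are performed. By Theorem 2 and Lemmas 7, 8 and 10, each stage takes $m^{1+o(1)}$ time. The total time is $(n/k)\,m^{1+o(1)}=nm^{10/11+o(1)}$. ∎

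## 4. All parametric trees: proof of Theorem 3

We use the output format from the last section of [1]: each vertex stores its parent edge as a function of $\lambda$. All vertices are reachable from the source $s$.

The product algorithm of [10] only adds, subtracts and compares reals. It therefore also works on lexicographically ordered tuples. This lets us represent infinite entries, break ties by the number of edges, and recover witnesses.

**The algorithm.** Let $U$ and $P$ be the cost matrices of the unparameterized and parameterized edges. Repeated squaring computes the min-plus closure $U^*$, or shows that $\lambda^*=-\infty$.

Let $D_j(v)$ be the least cost of an $s$–$v$ walk with exactly $j$ parameterized edges. Then $D_0$ is a row of $U^*$, and $D_j=D_0(PU^*)^j$. Multiplying the first $2^i$ rows $D_j$ by $(PU^*)^{2^i}$ gives the next $2^i$ rows, as in Keller-Gehrig's doubling method [17]. So $O(\log n)$ products give $D_0,\dots,D_n$. Multiplying these rows by $U$ and by $P$, with witnesses, gives for each $(j,v)$ the last edge of an optimal walk with the fewest edges.

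As in Karp's argument [4], $\lambda$ is feasible if and only if
$$D_n(v)-n\lambda\ge\min_{j<n}\big(D_j(v)-j\lambda\big)\quad\text{for all }v.$$
For necessity, remove a closed subwalk containing a parameterized edge. For sufficiency, the inequality lets us reduce any walk from $s$ to one with fewer than $n$ parameterized edges at no extra cost, so distances are bounded below. This determines $\lambda^*$ in $O(n^2)$ time.

For feasible $\lambda$, the right-hand side is the distance to $v$. Compute this lower envelope for each $v$, and use the stored edge for $(j,v)$ on the piece with index $j$.

Suppose $\lambda$ is not a breakpoint, and the chosen edge is $uv$. The stored walk's prefix to $u$ is shortest, so it has $u$'s unique optimal index. The walk stored for $u$ therefore has fewer edges than the one stored for $v$. Hence the parent edges form a shortest path tree. By continuity, each tree stays optimal at the ends of its interval.

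**The converse.** Let $X,Y$ be $n\times n$ matrices. By adding constants, assume their entries lie in $[0,W]$, and choose $M>2W$.

Build a path $s=a_0,a_1,\dots,a_n$ of parameterized edges, where $a_{i-1}a_i$ costs $(2i-1)M$. Add unparameterized edges $a_iu_j$ of cost $X_{ij}$ and $u_jv_l$ of cost $Y_{jl}$.

At $\lambda=2iM$, the distance to $a_t$ is $M((t-i)^2-i^2)$. So the distance to $v_l$ is $-Mi^2+\min_j(X_{ij}+Y_{jl})$, and the parent of $v_l$ identifies a minimizing $j$. Reading these $n$ trees gives the product in $\tilde O(n^2)$ further time. ∎
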